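\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\title{A polynomial analogue of Stevenhagen's conjecture and related problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q$ be an odd prime power and let $\gamma\in\FF_q$ be a non-square. The negative Pell equation $X^2-DY^2=\gamma$ can be soluble in $\FF_q[T]$ only if all prime factors of $D$ have even degree. Gorodetsky counted the monic squarefree $D$ of degree $2n$ with this property in the limit $q^n\to\infty$, and recorded as open the problem of finding how many of them give a soluble equation. We solve this problem for every odd $q$, in the same limit. As $n\to\infty$, the proportion tends to a constant which depends only on the power of $2$ dividing $q-1$. It is Stevenhagen's constant $0.5805\ldots$ if $q\equiv3\bmod4$, and it is strictly larger if $q\equiv1\bmod4$. The proof treats Frobenius as a random braid. It also gives the distribution of the $2$-parts of the class groups in this family.
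\end{abstract}

\section{Introduction}
Let $d>1$ be squarefree. The negative Pell equation $x^2-dy^2=-1$ has a rational solution exactly when $d$ is a sum of two squares. Stevenhagen \cite{steven} conjectured that the proportion of these $d$ for which it has an integral solution is $1-\alpha$, where
\begin{equation}
\alpha=\prod_{j\text{ odd}}(1-2^{-j})\approx0.41942 .
\end{equation}
Fouvry and Kl\"uners \cite{fouvry} obtained upper and lower bounds. Koymans and Pagano \cite{kp} proved the conjecture, building on the work of Smith \cite{smith}.

We study the polynomial analogue. Let $q$ be an odd prime power and let $\gamma\in\FF_q$ be a non-square. By a prime we mean a monic irreducible polynomial. For $D$ monic and squarefree, the equation
\begin{equation}\label{pell}
X^2-DY^2=\gamma,\qquad X,Y\in\FF_q[T],
\end{equation}
is insoluble unless every prime factor of $D$ has even degree. Call such $D$ \emph{special}, and let $B_3(2n,q)$ be the number of special polynomials of degree $2n$. Gorodetsky \cite[Thm.~2.1]{gor} proved that
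\begin{equation}\label{b3}
B_3(2n,q)=C_{q,3}\binom{n-\frac12}{n}q^{2n}+O\left(\frac{q^{2n-1}}{n^{3/2}}\right),
\end{equation}
with an absolute implied constant, where $C_{q,3}=1+O(1/q)$ is positive.

Let $B^-(2n,q)$ be the number of special $D$ of degree $2n$ for which \eqref{pell} is soluble. Bae and Jung \cite{bae} studied this quantity by means of $4$-ranks of class groups, following Fouvry and Kl\"uners. Its asymptotic behaviour is stated as an open problem in \cite[\S2.1]{gor}. We show that the answer depends on
\[
\nu=v_2(q-1).
\]
Let $\mathcal A_\nu(m)$ be the additive group of $m\times m$ matrices $C$ over $\ZZ_2$ with $C\equiv C^T\bmod2^\nu$, equipped with Haar probability measure. Put
\begin{equation}
y_\nu(m)=\int_{\mathcal A_\nu(m)}|\det C|_2\,dC,\qquad \delta_\nu=\lim_{m\to\infty}y_\nu(m).
\end{equation}
The numbers $y_\nu(m)$ are rational, and are computed by the recursion \eqref{rec}.

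\begin{thm}\label{main}
Uniformly in the odd prime power $q$,
\begin{equation}
\frac{B^-(2n,q)}{B_3(2n,q)}=\delta_\nu+o(1),\qquad n\to\infty.
\end{equation}
Moreover, $1-\alpha=\delta_1<\delta_2<\delta_3<\cdots$.
\end{thm}

Numerically, $\delta_1\approx0.58058$, $\delta_2\approx0.58325$ and $\delta_3\approx0.58333$. So the literal analogue of Stevenhagen's conjecture holds if and only if $q\equiv3\bmod4$. We also obtain a formula in the most general limit.

\begin{thm}\label{general}
Let $c(n,r)$ be the number of permutations of $n$ letters with $r$ cycles. Then
\begin{equation}
B^-(2n,q)\sim C_{q,3}\cdot q^{2n}\sum_{r=1}^n\frac{c(n,r)}{2^r\,n!}\,y_\nu(r-1),\qquad q^n\to\infty.
\end{equation}
\end{thm}

\begin{remark}
Solubility turns out to be governed by a $2$-adic matrix which is symmetric modulo $2^\nu$. Over $\ZZ$ only the first Artin pairing is symmetric, which corresponds to $\nu=1$. That roots of unity produce further symmetry was observed in \cite{lst,ms}. It is a known obstacle to the methods of \cite{smith,kp}; see the introduction of \cite{kps}.
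\end{remark}

Our proof does not use the results of \cite{smith,kp}, and it needs no governing fields or higher reciprocity laws. It rests on an invariance theorem for braids, stated in \S\ref{methods}. Other consequences are given in \S\ref{further}.

\section{Further applications}\label{further}
\subsection{Class groups}
Let $\Cl(D)$ be the $2$-part of the class group of $\FF_q[T,\sqrt D]$. Genus theory determines $\Cl(D)/2\Cl(D)$, so the group of interest is $2\Cl(D)$. For results on $4$-ranks in families of quadratic function fields, see \cite{bae,gl}. Let $G_\nu(m)$ be the quotient of $\ZZ_2^m$ by the rows of a random $C\in\mathcal A_\nu(m)$ and by one more independent Haar-random vector.

\begin{thm}\label{classthm}
Let $G$ be a finite abelian $2$-group. The proportion of special $D$ of degree $2n$ with $2\Cl(D)\cong G$ is
\[
\lim_{m\to\infty}\mathbb P\big(G_\nu(m)\cong G\big)+o(1),\qquad n\to\infty,
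\]
uniformly in $q$.
\end{thm}

\subsection{Prime factors of prescribed degrees}
The \emph{type} of a special polynomial is the list $\mathbf d=(d_1\le\dots\le d_r)$ of the degrees of its prime factors.

\begin{thm}\label{largeq}
Fix a type with $r$ parts. The proportion of $D$ of this type for which \eqref{pell} is soluble is $y_\nu(r-1)+o(1)$ as $q\to\infty$.
\end{thm}

For $r=2$ the proportion tends to $2/3$. For $r=3$ it tends to $9/14$ along $q\equiv3\bmod4$, and to $289/448$ along $q\equiv5\bmod8$. We prove nothing about the limit in which both $q$ and $r$ are fixed.

\section{Methods}\label{methods}
Put $N=2n$ and fix a type $\mathbf d$ with sum $N$. Cut $\{1,\dots,N\}$ into consecutive \emph{blocks} $E_1,\dots,E_r$ of sizes $d_1,\dots,d_r$. Let $x^+$ be the cyclic successor of $x$ in its block. Fix a total order on the primes which refines their order by degree, and write $D=P_1\cdots P_r$ with increasing factors.

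Let $\Conf_N$ be the space of $N$-tuples of distinct points of $\mathbb A^1$ over $\overline\QQ\subset\mathbb C$, with base point $o=(1,\dots,N)$. Paths are \'etale paths, composed from left to right. Increasing real tuples are always joined to one another by straight segments. The group $\BB=\pi_1(\Conf_N,o)$ is the profinite pure braid group, with Artin's generators $A_{xy}=A_{yx}$. For $J\subseteq[r]=\{1,\dots,r\}$, let $\beta_J$ be the result of deleting from $\beta$ all strands outside the blocks indexed by $J$. Artin's relations depend only on the relative order of the indices, so we may regard $\beta_J$ as an element of $\BB$.

Fix a prime of $\overline\QQ$ above the characteristic of $\FF_q$, and an element $\tau$ of its decomposition group which induces the $q$th power map. We lift the roots of primes of even degree to roots of unity of order prime to $q$. We pass between the two characteristics by Grothendieck's specialization theorem \cite[Exp.~XIII]{sga}. It says that, for the complement of a relative normal crossings divisor in a smooth proper scheme with odd residue characteristic, the geometric generic and special fibres have the same Galois covers of $2$-power degree.

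We make the following random choices once and for all. For each prime of even degree at most $N$, choose a root $\varrho$ uniformly and independently, and list the roots as $\varrho,\tau\varrho,\tau^2\varrho,\dots$. These lists, in order, form one point of a large configuration space. Choose a Haar-random path from the base point to it. For any set $\Sigma$ of these primes, forgetting the other coordinates gives a point $\mathbf a_\Sigma$ and a path $\kappa_\Sigma$ from the base point to $\mathbf a_\Sigma$.

Define $\phi$ on points by $(\phi\mathbf a)_{x^+}=\tau(\mathbf a_x)$. It also acts on paths, and it fixes $\mathbf a_D$ for every $D$ of type $\mathbf d$. Fix a path $\eta$ from $o$ to $\phi o$. The \emph{Frobenius braid} of $D$ is
\begin{equation}\label{frobbraid}
\beta(D)=\eta\,\phi(\kappa_D)\,\kappa_D^{-1}\in\BB.
\end{equation}
Since $\phi$ commutes with forgetting blocks,
\begin{equation}\label{cylinder}
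\beta(D)_J\text{ depends only on }(P_i)_{i\in J}\text{ and on the choices made for these primes.}
\end{equation}
We write $\EE_{\mathbf d}$ for the average over all $D$ of type $\mathbf d$ and over the random choices.

We now describe our test functions. Let $\beta$ be a word in the $A_{xy}^{\pm1}$, let $R\in[r]$, and let $s=(s_0,\dots,s_r)\in\{0,1\}^{r+1}$. Form the word $\beta(s)$ as follows. A letter $A_{xy}^{\pm1}$ with $x\in E_i$, $y\in E_k$ is erased unless $s_i=s_k=1$. If $i=k=R$, it is also erased when $s_0=0$. Every function of $s$ is a unique linear combination of the monomials $s_J=\prod_{i\in J}s_i$. For a profinite group $\Gamma$, put $\Gamma^{(1)}=\Gamma$, and let $\Gamma^{(k+1)}$ be the closure of $(\Gamma^{(k)})^2[\Gamma^{(k)},\Gamma]$. A function $f:\BB\to\ZZ_2$ is \emph{admissible} if
\begin{enumerate}
\item[(i)] $f\bmod2^k$ factors through $\BB/\BB^{(k+1)}$ for every $k$;
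\item[(ii)] for all words $\beta$, all $R$ and all $b\in\BB$, the coefficient of $s_J$ in $f(\beta(s)b)$ lies in $2^{|J|-1}\ZZ_2$.
\end{enumerate}

Call $S\subseteq[r]$ \emph{$j$-spaced} if each $d_i$ with $i\in S$ is at least $\ln^3n$ and occurs only once in $\mathbf d$, and if $d_k\ge d_i^{j+2}$ for all $i<k$ in $S$. A \emph{basic commutator of length $j$ on $S$} is a braid
\begin{equation}\label{basic}
[\cdots[[A_{a_1x},A_{a_2x}],A_{a_3x}],\cdots,A_{a_jx}],
\end{equation}
where $a_1,\dots,a_j,x$ lie in distinct blocks indexed by $S$, and $x$ is the largest of them. Here $[g,h]=ghg^{-1}h^{-1}$, and for $j=1$ we mean $A_{a_1x}$.

\begin{thm}\label{invariance}
Fix $j\ge1$. Suppose that $r\le\log_2n$ and that $S$ is $j$-spaced. Let $\Phi:\BB\to\mathbb C$, $|\Phi|\le1$, depend only on the residues modulo $2^{j+1}$ of at most $6r^2$ admissible functions. If $b$ is a product of at most $12$ basic commutators of length $j$ on $S$, then
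\begin{equation}
\EE_{\mathbf d}\,\Phi(\beta(D)b)-\EE_{\mathbf d}\,\Phi(\beta(D))\ll_j\exp(-c_j\ln^3n),
\end{equation}
where $c_j>0$ and the implied constant depend only on $j$.
\end{thm}

We prove this in \S\ref{equi}. In \S\ref{burau} we express solubility through admissible functions, and in \S\ref{count} we deduce the other theorems.

\begin{remark}
Several ideas here are borrowed. Frobenius was studied as a braid by Ihara \cite{ihara}, and modelled by a random braid by Boston and Ellenberg \cite{be}. Comparing discriminants at the vertices of a cube is Smith's idea \cite{smith}. Producing the cubes by repeated Cauchy--Schwarz comes from \cite{ks} and from Koymans, Pagano and Shusterman \cite{kps}, who credit the higher-dimensional version to Smith. They also found that diagonal pairings can be treated with cubes of one dimension less; Lemma \ref{admlem} contains our form of this. Shen \cite{shen} uses differences of cocycles on a free pro-$2$ group. Discarding the self-crossings of one block is suggested by Milnor's link homotopy. The papers \cite{kps,shen} obtain cancellation in individual pairings, in order to prove non-vanishing of $L$-functions. We need the joint distribution of all the pairings.
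\end{remark}

\section{The negative Pell equation and the Burau representation}\label{burau}
In this section the type is arbitrary, and so are the choices made in \S\ref{methods}.

\subsection{Cocycles}
Let $\pi$ be the pro-$2$ fundamental group of $\mathbb A^1\setminus\{1,\dots,N\}$. It is free on the standard loops $\sigma_1,\dots,\sigma_N$, and $\sigma_\infty=\sigma_1\cdots\sigma_N$ generates an inertia group at infinity. Define $\chi:\pi\to\{\pm1\}$ by $\chi(\sigma_x)=-1$. A cocycle $\psi:\pi\to\ZZ_2$, with $\psi(gh)=\psi(g)+\chi(g)\psi(h)$, is given by an arbitrary vector $u=(\psi(\sigma_x))_x$ in $H=\ZZ_2^N$. It vanishes on $\pi'=\ker\chi$ exactly when $u$ is a multiple of $\one=(1,\dots,1)$. Put
\[
V(u,u')=\sum_{x<y}(-1)^{x+y}u_xu'_y,\qquad \ip u{u'}=V(u,u')-V(u',u),\qquad z(u)=\psi(\sigma_\infty).
\]
Since $N$ is even, a direct computation gives
\begin{equation}\label{mod2}
z(u)=\sum_x(-1)^{x-1}u_x=\ip\one u,\qquad \ip u{u'}+z(u)z(u')\equiv u\cdot u'\bmod2,
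\end{equation}
and the alternating form $\ip\cdot\cdot$ is perfect.

\begin{lem}\label{simil}
Let $\vartheta$ be an automorphism of $\pi$ and let $c$ be odd. Suppose that $\vartheta(\sigma_\infty)=\sigma_\infty^c$ and that each $\vartheta(\sigma_x)$ is conjugate to some $\sigma_{x'}^c$. Then $F:\psi\mapsto\psi\circ\vartheta$ satisfies
\[
F\one=\one,\qquad (Fu)_x\equiv u_{x'}\bmod2,\qquad \ip{Fu}{Fu'}=c\ip u{u'}.
\]
\end{lem}
\begin{proof}
The first two claims hold because $\one=(1-\chi)/2$ and $\psi\bmod2$ is a homomorphism. For the third, make $\ZZ_2^2\times\ZZ_2\times\{\pm1\}$ into a group by
\[
(a,t,\epsilon)(a',t',\epsilon')=(a+\epsilon a',\ t+t'+\epsilon\det(a,a'),\ \epsilon\epsilon').
\]
An element $(a,t,-1)$ is an involution exactly when $t=0$. The homomorphism $h:\sigma_x\mapsto((u_x,u'_x),0,-1)$ sends $\sigma_\infty$ to $((z(u),z(u')),\ip u{u'},1)$. Since $h\circ\vartheta$ also sends the generators to such involutions, it is the homomorphism attached to $Fu,Fu'$. Now use $(a,t,1)^c=(ca,ct,1)$.
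\end{proof}

Artin's action $t_\beta$ of braids on $\pi$ fixes $\sigma_\infty$. It gives the Burau representation at $-1$, namely $\rho(\beta)\psi=\psi\circ t_\beta$. The half twist $\sigma_x\mapsto\sigma_x\sigma_{x+1}\sigma_x^{-1}$, $\sigma_{x+1}\mapsto\sigma_x$ acts by $u\mapsto u+\ip vuv$ with $v=e_x+e_{x+1}$. Squaring and conjugating, we get
\begin{equation}\label{transv}
\rho(A_{xy})u=u\pm2\ip{v_{xy}}uv_{xy},\qquad v_{xy}\equiv e_x+e_y\bmod2.
\end{equation}
The sign plays no role below. By \eqref{mod2}, $\ip{v_{xy}}u\equiv u_x+u_y\bmod2$.

Write $t_\kappa$ for the outer isomorphism given by transport along a path $\kappa$. Transport along $\kappa_D$ and specialization identify $\pi$ with the pro-$2$ fundamental group of $\mathbb A^1_{\overline\FF_q}\setminus\{D=0\}$. Frobenius then acts by the outer automorphism
\[
t_{\kappa_D}^{-1}\circ\tau\circ t_{\kappa_D}=t_{\kappa_D}^{-1}\circ t_{\phi\kappa_D}\circ\tau=t_{\beta(D)}\circ(t_\eta^{-1}\circ\tau).
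\]
As $\tau$ acts on inertia through the cyclotomic character, $t_\eta^{-1}\circ\tau$ has a representative to which Lemma \ref{simil} applies, with $c=q$ and $x'=x^+$. Let $F_0$ be its matrix, and put
\begin{equation}
F=F(\beta)=F_0\,\rho(\beta),\qquad\beta\in\BB.
\end{equation}
Then $F(\beta(D))$ is the matrix of Frobenius. For every $\beta$ we have $F\equiv\Pi\bmod2$, where $(\Pi u)_x=u_{x^+}$.

\subsection{The matrix \texorpdfstring{$M$}{M}}
Let $x_i$ be the last element of $E_i$, and define $\iota:\ZZ_2^r\to H$ by $\iota e_i=e_{x_i}$. For $\xi\in\ZZ_2^r$, let $\tilde\xi\in H$ have the value $\xi_i$ throughout $E_i$. The matrix
\begin{equation}\label{border}
\begin{pmatrix}F-1&-\iota\\ \iota^T&0\end{pmatrix}
\end{equation}
is invertible. Indeed, if $(\Pi-1)u\equiv\iota\zeta\bmod2$, then summing over each block gives $\zeta\equiv0$, and so $u\bmod 2$ is constant on blocks. Hence there are unique linear maps $U:\ZZ_2^r\to H$ and $W:\ZZ_2^r\to\ZZ_2^r$ with
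\begin{equation}\label{uw}
(F-1)U=2\iota W,\qquad \iota^TU=1.
\end{equation}
They satisfy $U\xi\equiv\tilde\xi\bmod2$, $U\one=\one$ and $W\one=0$. Define
\begin{equation}\label{mdef}
M(\xi,\zeta)=\ip{U\xi}{\iota W\zeta}+2V(\iota W\xi,\iota W\zeta),\qquad\Omega(\xi,\zeta)=\tfrac12\ip{U\xi}{U\zeta}.
\end{equation}
We identify bilinear forms with matrices. As the $d_i$ are even, \eqref{mod2} shows that $\Omega$ is integral. It also shows that $M=QW$ with $Q\equiv1\bmod2$, where
\[
Q(\xi,\zeta)=\ip{U\xi}{\iota\zeta}+2V(\iota W\xi,\iota\zeta).
\]
Expanding $\ip{FU\xi}{FU\zeta}=q\ip{U\xi}{U\zeta}$ by \eqref{uw} gives the first of the relations
\begin{equation}\label{symm}
M-M^T=(q-1)\Omega,\qquad M\one=0.
\end{equation}
The rows of $M$ and the functional $\omega=\Omega(\one,\cdot)$ belong to the dual $(\ZZ_2^r/\one)^*$.

\begin{proposition}\label{criterion}
Let $\beta=\beta(D)$. Equation \eqref{pell} is soluble if and only if $\omega$ lies in the row space of $M$. The group $2\Cl(D)$ is isomorphic to the quotient of $(\ZZ_2^r/\one)^*$ by $\omega$ and the rows of $M$.
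\end{proposition}
\begin{proof}
Let $c\in\FF_q^\times$ be the norm of a fundamental unit $\varepsilon$. Then \eqref{pell} is soluble exactly when $c$ is a non-square. Over $\overline\FF_q$ write $\varepsilon_0=\varepsilon/\sqrt c=X+Y\sqrt D$, so that $X^2-1=DY^2$. Choose $\varepsilon_m$ with $\varepsilon_{m+1}^2=\varepsilon_m$. Then
\[
\psi(g)=\big(g(\varepsilon_m)^{\chi(g)}/\varepsilon_m\big)_m\in\varprojlim\mu_{2^m}\cong\ZZ_2
\]
is a cocycle. Let $u$ be its vector. A fundamental unit stays fundamental when the constants are extended, so $\varepsilon_0$ is not a square and $u\bmod2$ is not constant. The character $\psi\bmod2$ belongs to $\varepsilon_1+\varepsilon_1^{-1}=\sqrt{2X+2}$. Thus $u_x$ is odd exactly at those roots of $D$ where $X=-1$; at the other roots $X=1$. Frobenius fixes the polynomial $X$ if $c$ is a square, and negates it otherwise. Accordingly, $\Pi u\equiv u$ or $\Pi u\equiv u+\one$ modulo $2$.

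The field generated over $\overline\FF_q(T)$ by the $\varepsilon_m$ is Galois over $\FF_q(T)$, so $u$ is an eigenvector of $F$ on $H/\one$. The eigenvalue is $q$, because $z\circ F=qz$, and $z(u)\ne0$ as $\varepsilon$ has a zero or a pole at each infinite place. Therefore
\[
(F-q)u=k\one,\qquad\text{where $k$ is odd if and only if \eqref{pell} is soluble.}
\]
The module $\ker z/\one$ embeds in the dual of the $2$-adic Tate module of the Jacobian of $y^2=D$. By Weil's theorem, the eigenvalues of $F$ on it have absolute value $\sqrt q$. So $u$ generates the $q$-eigenspace of $H/\one$. Since $(F-q)\one=(1-q)\one$, it follows that $k$ is odd if and only if $\one\in(F-q)H$.

The adjoint of $F-1$ is $qF^{-1}-1$. The last condition therefore says that $z=\ip\one\cdot$ is in the row space of $F-1$, that is, $z$ vanishes on the kernel of $F-1$ on $H\otimes\QQ_2/\ZZ_2$. By the invertibility of \eqref{border}, this kernel is
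\begin{equation}\label{kernel}
\{U\xi:\ \xi\in(\QQ_2/\ZZ_2)^r,\ 2M\xi=0\}.
\end{equation}
As $z(U\xi)=2\omega(\xi)$, the first claim follows by duality.

For the second, our representative $\vartheta$ of Frobenius is conjugation by an element $\mathrm{Fr}$ which normalizes $\langle\sigma_\infty\rangle$. So $\mathrm{Fr}$ lies in the decomposition group at infinity, and fixes $\sqrt D$. By class field theory, the characters of $\Cl(D)$ are the $\QQ_2/\ZZ_2$-valued characters of $\pi'\rtimes\langle\mathrm{Fr}\rangle$ which kill the $\sigma_x^2$, $\sigma_\infty$, $\mathrm{Fr}$ and their conjugates by $\sigma_1$. A character of $\pi'$ killing the $\sigma_x^2$ and their conjugates is determined by its values on the $\sigma_x\sigma_1$. Hence it is the restriction of a cocycle $u\in H\otimes\QQ_2/\ZZ_2$, unique modulo $\one$. Invariance under $\mathrm{Fr}$ says that $(F-1)u$ is constant. Vanishing on $[\sigma_1,\mathrm{Fr}]=\sigma_1\vartheta(\sigma_1)^{-1}$ says that this constant is $0$. The remaining condition is $z(u)=0$. By \eqref{kernel}, $\Cl(D)$ is the quotient of $(\ZZ_2^r/\one)^*$ by $2\omega$ and the rows of $2M$, as needed.
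\end{proof}

\subsection{Admissibility}
For $i\neq k$, let $\mathrm{lk}_{ik}:\BB\to\ZZ/2\ZZ$ count the letters $A_{xy}^{\pm1}$ with $x\in E_i$, $y\in E_k$.

\begin{lem}\label{admlem}
There are at most $6r^2$ admissible functions whose residues modulo $2^{j+1}$ determine, for every $j\ge1$,
\[
M\bmod2^j,\qquad\Omega\bmod2^j,\qquad\text{and}\quad M(\xi,\xi)\bmod2^{j+1}\text{ for all }\xi.
\]
\end{lem}
\begin{proof}
Put $g_i=(-1)^{\sum_{k\ne i}\mathrm{lk}_{ik}}$. The functions are
\begin{equation}\label{list}
\begin{gathered}
2W_{ik},\qquad\ip{Ue_i}{\iota e_k},\qquad\ip{Ue_i}{Ue_k}+z(Ue_i)z(Ue_k),\\
z(Ue_i),\qquad g_i,\qquad\lambda_i=W_{ii}-\tfrac12(g_i-1).
\end{gathered}
\end{equation}
Their residues determine $W$ and $\Omega$ modulo $2^j$, and $Q$ and the $W_{ii}$ modulo $2^{j+1}$. Since $Q\equiv1\bmod2$, they determine $M\bmod2^j$ and $M_{ii}\bmod2^{j+1}$. By \eqref{symm} they also determine $M_{ik}+M_{ki}\bmod2^{j+1}$. Condition (i) of admissibility holds because $\rho(\BB^{(k)})\equiv1\bmod2^k$. It remains to check (ii). Fix $\beta,R,b$, and regard $F=F(\beta(s)b)$ as a function of $s$.

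For $I\subseteq[r]$ let $\Lambda_I=\bigoplus_J2^{|J\setminus I|}\ZZ_2\,s_J$. This is a ring, and $2\Lambda_{I\cup\{k\}}\subseteq\Lambda_I$. It suffices to show that each function in \eqref{list} lies in $\Lambda_i$. Call a matrix, with rows and columns grouped into $r$ blocks, \emph{local} if its $(i,i)$ block has entries in $\Lambda_i$ and its $(i,k)$ block has entries in $2\Lambda_{ik}$ for $i\ne k$. We have $2\Lambda_{ik}\cdot2\Lambda_{kl}\subseteq2\Lambda_{il}$, also when $l=i$. So products of local matrices are local. Moreover, the \emph{$i$th reduction}, which takes the $(i,i)$ block modulo $2\Lambda_i$, is multiplicative. A local matrix which is invertible for every $s$ has a local inverse, since the inverse is a limit of its powers.

The constant matrices $F_0$ and $\rho(b)$ are local. Their reductions are a cyclic permutation matrix and the identity, respectively. A letter $A_{xy}^{\pm1}$ with $x\in E_i$, $y\in E_k$ contributes the factor $1\pm2s_is_k\,v_{xy}\ip{v_{xy}}\cdot$, with $s_0s_R$ in place of $s_is_k$ if $i=k=R$. An entry of $v_{xy}\ip{v_{xy}}\cdot$ carries a factor $2$ if its row is not $x$ or $y$, and another if its column is not. Thus this factor is local, and its reductions are the identity with two exceptions:
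\begin{itemize}
\item if $i\ne k$, the $i$th reduction is $1+2s_is_k\,e_xe_x^T$, and likewise for $k$;
\item if $i=k=R$, the $R$th reduction is $1+t(e_x+e_y)(e_x+e_y)^T$, where $t=2s_0s_R$.
\end{itemize}
So $F$ is local. Hence so are \eqref{border}, its inverse, $U$ and $2W$. The matrix of $\ip\cdot\cdot+z\otimes z$ is local by \eqref{mod2}, and $g_i$ is, up to sign, a product of factors $1-2s_is_k$. This settles every function in \eqref{list} except $\lambda_i$.

Finally, we show that $2W_{ii}=g_i-1$ in $\Lambda_i/2\Lambda_i$. Put $t=0$ if $i\ne R$. In this ring $2=t^2=0$ and $(1+2s_is_k)^2=1$. So the $i$th reduction of $F$ has the form $(1+t\sum vv^T)G$. Here $G$ is a monomial matrix whose underlying permutation is a cycle, and whose nonzero entries have square $1$ and product $g_i$. Each $v$ has two nonzero entries, both of square $1$.

Let $e=e_{x_i}$. Going round the cycle, we find a vector $u^0$, with entries of square $1$ and $u^0\cdot e=1$, such that $\ell=Gu^0$ equals $u^0+(g_i-1)e$. The $i$th reduction of \eqref{uw} reads
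\[
\Big(1+t\sum vv^T\Big)Gu-u=(2W_{ii})\,e,\qquad u\cdot e=1,
\]
and $u\equiv u^0\bmod t$ by uniqueness. Take the dot product with $\ell$. We have $\ell\cdot Gu=u^0\cdot u$ and $(v\cdot\ell)^2=1+1=0$. This gives $1-g_i=(2W_{ii})g_i$, and so $2W_{ii}=g_i-1$.
\end{proof}

\subsection{The effect of commutators}
By \eqref{symm}, $\overline M=M\bmod2$ is symmetric and kills $\one$. We call it the \emph{R\'edei matrix}. Fix a value of $\overline M$, with kernel $\overline K$ of dimension $e+1$. Fix a splitting $\ZZ_2^r=K\oplus K'$, where $K$ contains $\one$ and lifts $\overline K$. Then $M$ is perfect on $K'$. So for $\xi\in K$ there is a unique $\hat\xi\in\xi+2K'$ with $M(K',\hat\xi)=0$. Define forms on $K$ by
\[
\hat M(\xi,\zeta)=M(\hat\xi,\hat\zeta),\qquad\hat\Omega(\xi,\zeta)=\Omega(\hat\xi,\hat\zeta).
\]
Restricting functionals to the vectors $\hat\xi$ amounts to dividing by the rows $M(K',\cdot)$. Hence Proposition \ref{criterion} remains true with $K,\hat M,\hat\Omega$ in place of $\ZZ_2^r,M,\Omega$.

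The form $\hat M$ lies in the compact group $\MM_0$ of forms on $K$ which vanish modulo $2$ and satisfy \eqref{symm} for some integral $\hat\Omega$. For $j\ge1$, let $\MM_j$ be the subgroup defined by
\begin{equation}\label{three}
\hat M\equiv0\bmod2^j,\qquad\hat\Omega\equiv0\bmod2^j,\qquad\hat M(\xi,\xi)\equiv0\bmod2^{j+1}\text{ for all }\xi.
\end{equation}
Its index is bounded in terms of $e$ and $j$.

Let $j\ge2$ and let $\mathfrak s$ be a quadratic form on $H/2H$, whose polar form has matrix $Z$. We say that $b\in\BB$ has \emph{symbol $\mathfrak s$ at level $j$} if
\[
\rho(b)\equiv1+2^jZ\bmod2^{j+1},\qquad\ip u{\rho(b)u}\equiv2^{j+1}\mathfrak s(u)\bmod2^{j+2}\quad(u\in H).
\]
Since $2j\ge j+2$, symbols add when braids are multiplied.

\begin{lem}\label{symbol}
Let $j\ge2$ and $|S|\ge j+2$. Let $a,a',c,c'$ lie in four distinct blocks indexed by $S\setminus\{\max S\}$. Some product of at most four basic commutators of length $j$ on $S$ has symbol $(u_a+u_{a'})(u_c+u_{c'})$ at level $j$.
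\end{lem}
\begin{proof}
Let $b_j$ be the braid \eqref{basic} and let $v_k=v_{a_kx}$. Note that $\ip{v_k}{v_l}$ is odd for $k\ne l$. Put $v=v_j$, and suppose inductively that $v'=\rho(b_{j-1})v$ equals $v+2^{j-1}w$. By \eqref{transv},
\[
\rho(b_j)u=u\pm2^j\big(\ip wuv+\ip vuw\big)\pm2^{2j-1}\ip wuw-2^{j+1}\ip wv\ip vuv'.
\]
Induction now shows that, modulo $2$, $w\equiv v_1$ for $j=2$ and $w\equiv v_1+v_2$ for $j\ge3$. Write $v_k$ also for the linear form $u_{a_k}+u_x$. The same formula shows that $b_2$ has symbol $v_1^2+v_1v_2+v_2^2$, and that $b_j$ has symbol $(v_1+v_2)v_j$ for $j\ge3$.

Take $x\in E_{\max S}$. If $j=2$, multiply the four commutators with $a_1\in\{a,a'\}$ and $a_2\in\{c,c'\}$. If $j\ge3$, multiply two commutators with $a_1=a$, $a_2=a'$ and $a_j\in\{c,c'\}$.
\end{proof}

Write $\Delta$ for the change in a quantity when $\beta$ is replaced by $\beta b$. Suppose that $\rho(b)\equiv1+2^jZ\bmod2^{j+1}$ with $j\ge1$. By \eqref{uw}, $\Delta U=2^j\dot U$ and $\Delta W=2^{j-1}\dot W$, where $\dot U,\dot W$ are determined modulo $2$ by
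\begin{equation}\label{first}
(\Pi-1)\dot U\xi+\Pi Z\tilde\xi\equiv\iota\dot W\xi,\qquad\iota^T\dot U\equiv0.
\end{equation}
Summing over blocks gives $\xi\cdot\dot W\zeta\equiv\tilde\xi\cdot Z\tilde\zeta$. Also $\Delta Q\equiv0\bmod2^j$. Hence, modulo $2^j$,
\begin{equation}\label{delta}
\Delta M(\xi,\zeta)\equiv2^{j-1}\,\tilde\xi\cdot Z\tilde\zeta,\qquad
\Delta\Omega(\xi,\zeta)\equiv2^{j-1}\big(\dot U\xi\cdot\tilde\zeta+\tilde\xi\cdot\dot U\zeta\big).
\end{equation}
Below, $\xi_i$ also denotes the $i$th coordinate functional, and $v\wedge w=v\otimes w-w\otimes v$.

\begin{lem}\label{perturb}
In each of the following cases $\overline M$ is unchanged, and the stated congruences hold.
\begin{enumerate}
\item[(a)] If $j\ge2$, then $\Delta\hat M(\xi,\zeta)\equiv2^{j-1}\tilde\xi\cdot Z\tilde\zeta\bmod2^j$ and $\Delta\hat\Omega\equiv0\bmod2^{j-1}$.
\item[(b)] Let $a\in E_i\setminus\{x_i\}$. If $Z\tilde\xi\equiv w(\xi)(e_a+e_{a^+})\bmod 2$ for all $\xi\in\ZZ_2^r$, then $\Delta\hat M\equiv0$ and $\Delta\hat\Omega\equiv2^{j-1}\xi_i\wedge w$ modulo $2^j$.
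\item[(c)] If $j\ge2$, $b$ has symbol $\mathfrak s$, and $Z\tilde\xi\equiv0\bmod 2$ for all $\xi\in K$, then $\Delta\hat M\equiv\Delta\hat\Omega\equiv0\bmod2^j$ and $\Delta\hat M(\xi,\xi)\equiv2^j\mathfrak s(\tilde\xi)\bmod2^{j+1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Any power of $2$ which divides $(\Delta M)(\cdot,\hat\xi)$ divides $\Delta\hat\xi$. Also, $M(\hat\xi,\cdot)$ and $M(\cdot,\hat\xi)$ are even. So (a) follows from \eqref{delta}. In (b) we have $\Pi e_{a^+}=e_a$, so the solution of \eqref{first} is $\dot U\xi\equiv w(\xi)e_a$, $\dot W\equiv0$. Again \eqref{delta} gives the claim.

For (c), fix $\xi\in K$, keep the old vector $\hat\xi$, and put $u=U\hat\xi$. Denote new values by a prime. By \eqref{first}, $u'=U'\hat\xi\equiv u\bmod2^{j+1}$ and $W'\hat\xi\equiv W\hat\xi\bmod2^j$. Hence $\Delta\hat\xi\equiv0\bmod2^j$, and the first two congruences follow. As $M'$ is symmetric modulo $2$, we also get $\hat M'(\xi,\xi)\equiv M'(\hat\xi,\hat\xi)\bmod2^{j+1}$. By \eqref{mdef},
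\[
2M(\hat\xi,\hat\xi)=\ip u{Fu}+4V(\iota W\hat\xi,\iota W\hat\xi).
\]
Work modulo $2^{j+2}$. The second term does not change. Since $F'u\equiv u\bmod2$, the number $\ip h{F'u}+\ip u{F'h}$ is even for every $h\in H$, and so $\ip{u'}{F'u'}\equiv\ip u{F'u}$. Finally $Fu\equiv u\bmod4$, so
\[
\ip u{F'u}-\ip u{Fu}=q\ip{F^{-1}u}{(\rho(b)-1)u}\equiv q\ip u{\rho(b)u}\equiv2^{j+1}\mathfrak s(\tilde\xi).\qedhere
\]
\end{proof}

Call $S\subseteq[r]$ \emph{$j$-rich} for $\overline M$ if every functional $\ell$ on $\overline K$ with $\ell(\one)=1$ is the restriction of $\xi_i$ for at least $j+6$ indices $i\in S$.

\begin{proposition}\label{flip}
Let $\theta$ be a nontrivial character of $\MM_0$, and let $j$ be least such that $\theta$ is trivial on $\MM_j$. Let $\Phi(\beta)=\theta(\hat M(\beta))$ if $M(\beta)\equiv\overline M\bmod2$, and $\Phi(\beta)=0$ otherwise. Then $\Phi$ depends only on the functions \eqref{list} modulo $2^{j+1}$, and there is $b\in\BB$ with
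\[
\Phi(\beta b)=-\Phi(\beta)\qquad\text{for all }\beta\in\BB.
\]
If $S$ is $j$-rich, then $b$ may be taken to be a product of at most $12$ basic commutators of length $j$ on $S$.
\end{proposition}
\begin{proof}
The residue of $M$ modulo $2^j$ determines $\hat\xi\bmod2^j$, and $M(\hat\xi,\hat\xi)\bmod2^{j+1}$ depends on $\hat\xi$ only modulo $2^j$. So the first claim follows from Lemma \ref{admlem}.

Impose the three conditions \eqref{three} one at a time, to get $\MM_{j-1}\supseteq\MM'\supseteq\MM''\supseteq\MM_j$. Here $\MM'=\MM_0$ if $j=1$. The three successive quotients embed in the following $\FF_2$-spaces:
\begin{enumerate}
\item[(a)] the alternating forms on $\overline K/\one$, by $\hat M/2^{j-1}$ (for $j\ge2$);
\item[(b)] the alternating forms on $\overline K$, by $\hat\Omega/2^{j-1}$;
\item[(c)] the linear forms on $\overline K/\one$, by $\hat M(\xi,\xi)/2^j$. This is linear because, on $\MM''$, the form $\hat M/2^j$ is symmetric modulo $2$.
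\end{enumerate}
The character $\theta$ induces a nontrivial character of one of these quotients. It suffices, for each of the three spaces and each member of a spanning set, to find $b$ such that $\Delta\hat M$ always lies in the corresponding subgroup and represents that member. In each case we use the part of Lemma \ref{perturb} with the same letter.

First we ignore $S$. Let $a\in E_i\setminus\{x_i\}$ and $c\in E_k$, with $i\ne k$. For (a), multiply suitable braids $A_{ac}^{2^{j-1}}$; this is possible as the forms $(\xi_i+\xi_k)^{\otimes2}$ span all symmetric forms on $\FF_2^r/\one$. For (b), the braid $A_{ac}^{2^{j-1}}A_{a^+c}^{2^{j-1}}$ gives $\xi_i\wedge\xi_k$. For (c), the braid $A_{ac}^{2^j}$ gives $\xi_i+\xi_k$; here we use Lemma \ref{perturb}(a) with $j+1$ in place of $j$. This proves that $b$ exists. It also proves the last claim for $j=1$, since by richness we may take $i,k\in S$.

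Now let $j\ge2$ and let $S$ be $j$-rich. Richness allows all the choices of distinct blocks below. Every functional on $\overline K/\one$ has the form $\xi_i+\xi_k$ with $i,k\in S$.

For (a), the braids of Lemma \ref{symbol} give all forms $v\wedge w$, with $v,w$ functionals on $\overline K/\one$.

For (b), let $w=u_c+u_{c'}$ with $c\in E_k$, $c'\in E_l$, where $\xi_l=\xi_i$ on $\overline K$. Take $a'$ in a fourth block. Multiplying braids with symbols $(u_a+u_{a'})w$ and $(u_{a^+}+u_{a'})w$ gives the symbol $(u_a+u_{a^+})w$. The resulting form on $\overline K$ is $\xi_i\wedge(\xi_k+\xi_l)=\xi_i\wedge\xi_k$.

For (c), let $\ell$ be a functional on $\overline K/\one$. Choose three forms $w_1,w_2,w_3$ of the shape $u_a+u_{a'}$, using six distinct blocks, each of which induces $\ell$. A product of at most $12$ basic commutators has symbol $\mathfrak s=w_1w_2+w_2w_3+w_3w_1$. For $\xi\in K$, each $w_m$ occurs twice in $Z\tilde\xi$ with coefficient $\ell(\xi)$, so $Z\tilde\xi\equiv0$. On the other hand $\mathfrak s(\tilde\xi)=3\ell(\xi)^2=\ell(\xi)$, as needed.
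\end{proof}

\section{Counting soluble equations}\label{count}
Let $p_m(e)$ be the probability that a uniform symmetric $m\times m$ matrix over $\FF_2$ has corank $e$. By \cite{mac}, with $\binom me_2$ the Gaussian binomial coefficient,
\begin{equation}\label{pme}
p_m(e)=\binom me_2\,2^{\binom e2-em}\prod_{\substack{i\le m-e\\ i\text{ odd}}}(1-2^{-i}),\qquad
p(e):=\lim_{m\to\infty}p_m(e)=\frac{\alpha}{\prod_{i=1}^e(2^i-1)}.
\end{equation}
Euler's identities give $\sum_e p(e)=1$.

Let $\nu\ge1$ and condition $C\in\mathcal A_\nu(m)$ on its reduction modulo $2$, of corank $e$. After a change of basis, the kernel is spanned by the first $e$ basis vectors. The corner $C_{11}$ is then Haar-random in $2\mathcal A_{\nu-1}(e)$, independently of the other entries. The same holds for its translate $C_{11}-C_{12}C_{22}^{-1}C_{21}$, which has the same cokernel as $C$. Hence
\begin{equation}\label{rec}
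y_\nu(m)=\sum_{e=0}^mp_m(e)\,2^{-e}y_{\nu-1}(e),\qquad\delta_\nu=\sum_{e\ge0}p(e)\,2^{-e}y_{\nu-1}(e),
\end{equation}
where $y_\nu(0)=1$, and $y_\nu(m)\to\delta_\nu$ uniformly in $\nu$. Likewise, the limiting law of $G_\nu(m)$ is that of
\begin{equation}\label{model}
\ZZ_2^e/\langle\text{rows of }2C,\ \omega\rangle,
\end{equation}
where $e$ has law $p$, and $C\in\mathcal A_{\nu-1}(e)$ and $\omega\in\ZZ_2^e$ are independent and Haar-random.

\subsection{Typical types and R\'edei matrices}
All estimates in this subsection are uniform in $q$. Call $i\in[r]$ \emph{small} if $d_i<\ln^3n$, and \emph{large} otherwise. Let $r_0$ be the number of small indices.

\begin{lem}\label{types}
Fix $k,L\ge1$. As $n\to\infty$, a proportion $1-o(1)$ of special $D$ of degree $2n$ have the following properties: $\frac14\ln n\le r\le\log_2n$; $r_0\le3\ln\ln n$; the $d_i$ with $i$ large are distinct; and there is a $k$-spaced set $S$ of size $L$.
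\end{lem}
\begin{proof}
Give each prime of degree $2d$ a weight $w_d\in[0,2]$, and give $D$ the product of the weights of its factors. Let $a_mq^{2m}$ be the total weight in degree $2m$. There are at most $q^{2d}/2d$ primes of degree $2d$. Writing $\deg D=\sum_{P\mid D}\deg P$, we obtain
\[
2n\,a_n\le\sum_{d\le n}w_da_{n-d}\le2\exp\Big(\sum_{d\le n}\frac{w_d}{2d}\Big).
\]
By \eqref{b3}, the mean weight is therefore $\ll\exp\big(\sum_{d\le n}(w_d-1)/2d\big)$. In particular, the means of $2^r$, $2^{-r}$ and $2^{r_0}$ are $O(n^{1/2})$, $O(n^{-1/4})$ and $O(\ln^{3/2}n)$. Markov's inequality gives the bounds on $r$ and $r_0$. By \eqref{b3}, a large degree is repeated with probability
\[
\ll\sum_{\ln^3n\le2d\le n}\frac1{d^2}\Big(\frac n{n-2d+1}\Big)^{1/2}=o(1).
\]
Finally, put $\epsilon=1/(k+2)$. Using weights $0$ and $1$, we see that almost all $D$ have a prime factor with degree in each interval $(n^{\epsilon^{2t}},n^{\epsilon^{2t-1}}]$, $1\le t\le L$. Choose one factor from each.
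\end{proof}

\begin{lem}\label{redei}
Fix $e,k,L$. Let $\mathbf d$ and $S$ be as in Lemma \ref{types}, and let $\overline M$ be the R\'edei matrix of $\beta(D)$, for a random $D$ of type $\mathbf d$. Then $\dim\overline K=e+1$ with probability $p(e)+o(1)$. If $L$ is large in terms of $e$ and $k$, the probability that $\dim\overline K=e+1$ and $S$ is not $k$-rich is at most $2L^{-1/3}+o(1)$.
\end{lem}
\begin{proof}
By \eqref{delta} with $j=1$, for $i\ne l$ the entry $\overline M_{il}$ equals $\mathrm{lk}_{il}(\beta)$ plus a constant. Now $\mathrm{lk}_{il}$ is the monodromy of the square root of the resultant $\prod_{x\in E_i,y\in E_l}(\mathbf a_x-\mathbf a_y)$. At $\mathbf a_D$, the element $\tau$ multiplies this square root by the Legendre symbol $(P_i/P_l)$. So, by \eqref{frobbraid}, $(-1)^{\overline M_{il}}=\pm(P_i/P_l)$, with a sign independent of $D$.

Fix the primes with small indices. If $i$ is large and $f$ is a nonempty product of other factors of $D$, then Weil's bound shows that the mean of $(P_i/f)$ over $P_i$ is $O(nq^{-d_i/2})$. Since $2^{r^2}nq^{-d_i/2}=o(1)$, we may assume, at a cost of $o(1)$, that the entries $\overline M_{il}$ with $i<l$ and $l$ large are independent and uniform.

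As $\overline M\one=0$, deleting the last row and column lowers the corank by one. In the remaining matrix the diagonal entries are independent and uniform too. Reveal the large rows and columns one at a time. The corank moves from $c$ to $c-1$, $c$, $c+1$ with probabilities $1-2^{-c}$, $2^{-c-1}$, $2^{-c-1}$. It starts at most at $r_0$, and has drift at most $-1/4$ while positive. So it reaches $0$ within $4r_0$ steps on average. After $m$ further steps its law is $p_m$. Since $r_0=o(r)$, the first claim follows.

Changing $\overline M_{il}$, together with the diagonal, adds $e_i+e_l$ to $\overline M\xi$ when $\xi_i\ne\xi_l$. If $\xi$ is not constant on the large indices, the available pairs $\{i,l\}$ form a connected graph on $[r]$, so $\overline M\xi=0$ with probability $2^{1-r}$. There are at most $2^{r_0+1}$ other non-constant vectors, and each lies in $\overline K$ with probability at most $2^{r_0-r}$. By Chebyshev's inequality, a proportion at most $L^{-1/3}$ of all $\xi$ violate
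\[
\Big|\sum_{i\in S}(-1)^{\xi_i}\Big|\le L^{2/3}.
\]
So, outside an event of probability $2L^{-1/3}+o(1)$, this holds for every non-constant $\xi\in\overline K$. By Fourier inversion on $\overline K$, each $\ell$ with $\ell(\one)=1$ then occurs for at least $2^{-e}L-L^{2/3}$ indices in $S$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{classthm}}\label{mainproof}
Fix $e$, then $k$, then $L$. By Lemma \ref{types}, it suffices to treat each type described there. Fix its set $S$. Consider a matrix $\overline M$ with $\dim\overline K=e+1$ for which $S$ is $k$-rich, and a nontrivial character $\theta$ of $\MM_0/\MM_k$. Proposition \ref{flip} and Theorem \ref{invariance} give
\[
\EE_{\mathbf d}\,\Phi(\beta(D))\ll_k\exp(-c\ln^3n),\qquad c=c(k)>0.
\]
There are at most $2^{r^2}=\exp(O(\ln^2n))$ matrices $\overline M$. Thus, with a total error $o(1)$, the class of $\hat M$ in $\MM_0/\MM_k$ is uniformly distributed conditionally on each such $\overline M$.

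Take a basis of $K$ which contains $\one$. A Haar-random element of $\MM_0$ consists of an $e\times e$ block $2C$, a row $(q-1)\omega$ and a zero column. Here $C\in\mathcal A_{\nu-1}(e)$ and $\omega\in\ZZ_2^e$ are independent and Haar-random. Since $q-1$ is even, the condition of Proposition \ref{criterion} says that $\omega$ lies in the row space of $2C$. This has probability
\[
\int|\det2C|_2\,dC=2^{-e}y_{\nu-1}(e).
\]
The group in that proposition becomes \eqref{model}. Both the condition and the group are determined by the class modulo $\MM_k$, unless $2^k\mid\det2C$. The probability of this exception tends to $0$ as $k\to\infty$, uniformly in $\nu$. Indeed, $\det C$ has degree one in each of the independent uniform diagonal entries, and the coefficient of their product is $1$.

Now let $n\to\infty$, then $L\to\infty$, then $k\to\infty$, and sum over $e$ using Lemma \ref{redei}. By \eqref{rec} and \eqref{model}, this proves both asymptotic formulas. The inequalities between the $\delta_\nu$ are proved in \S\ref{constant}.

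\subsection{Proof of Theorems \ref{largeq} and \ref{general}}
Fix $\mathbf d$ and $k$. The polynomials of type $\mathbf d$ arise equally often from the $\phi$-fixed points $\mathbf a\in\Conf_N(\overline\FF_q)$. Choose such a point uniformly, choose a Haar-random path to its lift, and define $\beta$ by \eqref{frobbraid}. The results of \S\ref{burau} apply to this braid.

The space $\Conf_N\cong\mathbb A^1\times\mathbb G_m\times M_{0,N+1}$ has a smooth compactification over $\ZZ$ with relative normal crossings boundary. So the cover with group $\BB/\BB^{(k)}$ has a geometrically connected reduction, on which $\phi$ acts. The pairs (point, class of path) for which $\beta$ has a given image in $\BB/\BB^{(k)}$ are the $\FF_q$-points of a twist of this reduction. The Betti numbers of the reductions of a fixed variety are bounded independently of the characteristic. By Deligne's bound, each twist has $q^N+O_{N,k}(q^{N-1/2})$ points. Hence $\beta$ equidistributes in $\BB/\BB^{(k)}$ as $q\to\infty$.

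It follows that the entries of $\overline M$ above the diagonal become independent and uniform, so $e$ has limiting law $p_{r-1}$. By Proposition \ref{flip}, the mean of each function $\Phi$ there tends to $0$. As in \S\ref{mainproof}, the proportion of soluble equations is $\sum_ep_{r-1}(e)2^{-e}y_{\nu-1}(e)+o(1)$. By \eqref{rec}, this proves Theorem \ref{largeq}.

For Theorem \ref{general}, we may pass to a subsequence along which $n$ is constant or $n\to\infty$. In the first case, the number of special $D$ with $r$ factors is $\sim q^{2n}c(n,r)/(2^rn!)$, and Theorem \ref{largeq} applies. In the second case, use
\[
\sum_r\frac{c(n,r)}{n!}x^r=\binom{n+x-1}n
\]
with $x=\frac12$ and $x=\frac14$. It shows that the weights $c(n,r)/(2^rn!)$ have sum $\binom{n-1/2}n$, and that bounded $r$ carry a vanishing share of this sum. Since $y_\nu(m)\to\delta_\nu\ge\alpha$ uniformly in $\nu$, the claim follows from Theorem \ref{main} and \eqref{b3}.

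\subsection{The constant \texorpdfstring{$\delta_\nu$}{delta}}\label{constant}
Column reduction of an unrestricted matrix gives the initial values for \eqref{rec}:
\[
y_0(m)=\prod_{i=1}^m\frac{1-2^{-i}}{1-2^{-i-1}}=\frac{2^m}{2^{m+1}-1}.
\]
Hence
\[
\delta_1=\sum_{e\ge0}\frac{p(e)}{2^{e+1}-1}=\sum_{e\ge1}p(e)=1-\alpha.
\]
We have $y_1(m)=y_0(m)$ for $m\le1$, and $y_1(2)=\frac9{14}>\frac47=y_0(2)$. For $m\ge3$, \eqref{pme} gives
\[
y_1(m)\ge p_m(0)+\tfrac13p_m(1)\ge\big(1+\tfrac7{24}\big)\alpha>\tfrac8{15}\ge y_0(m).
\]
The coefficients in \eqref{rec} are positive. By induction, $y_{\nu}(m)\ge y_{\nu-1}(m)$ for all $\nu\ge1$, with strict inequality for $m\ge2$. Therefore $\delta_{\nu+1}>\delta_\nu$.

\section{Equidistribution}\label{equi}
It remains to prove Theorem \ref{invariance}. We need two lemmas.

\subsection{Separating the top-order term}
Let $I\subseteq[r]$ have $j+1$ elements and let $R=\max I$. Let $\BB_I$ be the braid group on the blocks indexed by $I$. Let $\NN$ be its closed normal subgroup generated by the $A_{xy}$ with $x,y\in E_R$.

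\begin{lem}\label{top}
An admissible function can be written as
\[
f(\beta)\equiv f^*(\beta_I)+\sum_{i\in I}f_i(\beta_{[r]\setminus\{i\}})\bmod2^{j+1},
\]
where $f^*$ factors through $\BB_I/\NN\BB_I^{(j+2)}$.
\end{lem}
\begin{proof}
For $J\subseteq[r]$ put $\nabla_Jf(\beta)=\sum_{J'\subseteq J}(-1)^{|J\setminus J'|}f(\beta_{J'})$. This depends only on $\beta_J$, and $f=\sum_J\nabla_Jf$. By continuity we may assume that $\beta$ is a word. Then $\nabla_Jf(\beta)$ is the sum of the coefficients of $s_J$ and $s_0s_J$ in $f(\beta(s))$. Modulo $2^{j+1}$, all monomials in at least $j+2$ variables have coefficient zero. So the terms with $J\supsetneq I$ vanish, and those with $J\not\supseteq I$ make up the $f_i$. The remaining term $f^*=\nabla_If$ is congruent to the coefficient of $s_I$, which is computed at $s_0=0$. Appending a conjugate of $A_{xy}^{\pm1}$, with $x,y\in E_R$, does not change the braid $\beta(s)$ when $s_0=0$. Hence $f^*$ is invariant under $\NN$. Invariance under $\BB_I^{(j+2)}$ is condition (i).
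\end{proof}

\subsection{Varying the last prime}
Let $\Sigma$ be a nonempty set of primes of even degrees less than $d$, with total degree $m$, where $d\le N$ is even. Let $P$ be a uniformly random prime of degree $d$. Let $\widetilde\BB$ be the profinite pure braid group on $m+d$ strands, and let $\tilde\beta$ be the Frobenius braid of $\Sigma\cup\{P\}$. Let $\widetilde\NN$ be the closed normal subgroup generated by the $A_{xy}$ with $x,y>m$.

\begin{lem}\label{cheb}
Let $\Psi$ be a function on $\widetilde\BB/\widetilde\NN\widetilde\BB^{(j+2)}$ with $|\Psi|\le1$. Suppose that $\tilde b\in\widetilde\BB$ becomes trivial when the last $d$ strands are deleted. Condition on the roots chosen for the primes of degree other than $d$, and on the projection of the random path to their coordinates. Then
\[
\EE\,\Psi(\tilde\beta\tilde b)-\EE\,\Psi(\tilde\beta)\ll2^{O_j(m^{j+1})}q^{-d/2}.
\]
\end{lem}
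\begin{proof}
Enlarge $\Conf_{m+d}$ by allowing the last $d$ coordinates to coincide with one another. The new space has fundamental group $\widetilde\BB/\widetilde\NN$. It fibres over $\Conf_m$, and the fibre over $\mathbf a_\Sigma$ is $\mathcal Y^d$, where $\mathcal Y$ is the complement in $\mathbb A^1$ of the roots of the primes in $\Sigma$. The point $0\in\mathcal Y$ is fixed by $\tau$. Put $\Gamma=\pi_1(\mathcal Y,0)$, and fix a lift $\kappa_0$ of $\kappa_\Sigma$ from the base point to $(\mathbf a_\Sigma,0,\dots,0)$. Through $\kappa_0$, the group $\Gamma^d$ maps onto the kernel of $\widetilde\BB/\widetilde\NN\to\pi_1(\Conf_m)$. This kernel contains $\tilde b$.

Under our conditioning, $\kappa_{\Sigma\cup\{P\}}$ is Haar-random among the lifts of $\kappa_\Sigma$. Indeed, the conditional law is invariant under all conjugates of those $A_{xy}$ which involve a root of $P$. So in the enlarged space this path has the law of $\kappa_0\cdot(\kappa_1,\dots,\kappa_d)$. Here $\varrho$ is the lift of a uniform element of degree $d$ over $\FF_q$, and the $\kappa_x$ are independent Haar-random paths in $\mathcal Y$ from $0$ to $\tau^{x-1}\varrho$. By \eqref{frobbraid}, $\tilde\beta$ is, modulo $\widetilde\NN$, a constant times the image of $(w_1,\dots,w_d)\in\Gamma^d$, where
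\[
w_1=\tau(\kappa_d)\kappa_1^{-1},\qquad w_x=\tau(\kappa_{x-1})\kappa_x^{-1}\quad(2\le x\le d).
\]
Put $G=\Gamma/\Gamma^{(j+2)}$. Since $\Gamma$ has $m$ generators, $|G|\le2^{O_j(m^{j+1})}$. It suffices to show that $(w_x)$ is within $O(m|G|q^{-d/2})$ of the uniform distribution on $G^d$, in total variation.

The elements $w_2,\dots,w_d$ are uniform, and independent of one another and of $(\varrho,\kappa_1)$. Moreover,
\[
\tau^{d-1}(w_2)\cdots\tau(w_d)\,w_1=\tau^d(\kappa_1)\kappa_1^{-1}.
\]
So we need only consider the right-hand side. The pair $(\varrho,\kappa_1)$ defines a point $y$ of the connected $G$-cover of $\mathcal Y$. The subgroup $\Gamma^{(j+2)}$ is characteristic, so $\tau$ acts on this cover. By specialization, the cover reduces to a geometrically connected tame cover over $\FF_q$, on which $\tau$ acts as Frobenius. For $g\in G$, the points with $\tau^dy=gy$ correspond to the $\FF_{q^d}$-points of a twist. Its genus and its number of punctures are $O(m|G|)$. By Weil's bound there are $q^d+O(m|G|q^{d/2})$ such points, and $O(|G|q^{d/2})$ of them lie over elements of degree less than $d$. Hence each $g$ has probability $|G|^{-1}+O(mq^{-d/2})$, as needed.
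\end{proof}

\subsection{Proof of Theorem \ref{invariance}}
Right translates of admissible functions are admissible. By telescoping, we may therefore assume that $b$ is a single basic commutator. We may also assume that $\Phi$ is real. Let $I\subseteq S$ index the $j+1$ blocks which occur in $b$, let $R=\max I$, and put $I'=I\setminus\{R\}$.

Apply Lemma \ref{top} to each of the given admissible functions, and split according to the values of all the $f_i$ modulo $2^{j+1}$. Deleting any block in $I$ makes $b$ trivial, so these values are the same for $\beta$ and $\beta b$. Thus $\Phi(\beta b)-\Phi(\beta)$ is a sum of $2^{O_j(r^2)}$ terms of the form
\begin{equation}\label{term}
h(\beta_I)\prod_{i\in I}c_i(\beta_{[r]\setminus\{i\}}),\qquad h(\beta_I)=g(\beta_Ib)-g(\beta_I).
\end{equation}
Here the $c_i$ take the values $0$ and $1$, and $g$ is a function on $\BB_I/\NN\BB_I^{(j+2)}$ with $|g|\le1$.

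Let $\mathcal T$ be the average of \eqref{term} at $\beta=\beta(D)$. The degrees $d_i$, $i\in I$, occur only once in $\mathbf d$. So these $P_i$ are uniform, and independent of one another and of the remaining factors. By \eqref{cylinder}, $c_i$ does not depend on $P_i$. Apply the Cauchy--Schwarz inequality once for each $i\in I'$. Each application removes $c_i$ and replaces $P_i$ by two independent copies $P_i^0,P_i^1$. We obtain
\begin{equation}\label{box}
|\mathcal T|^{2^j}\le\EE\prod_{\epsilon\in\{0,1\}^{I'}}c_R\big(\beta(D_\epsilon)_{[r]\setminus\{R\}}\big)\,h\big(\beta(D_\epsilon)_I\big),
\end{equation}
where $D_\epsilon$ has the factors $P_i^{\epsilon_i}$ for $i\in I'$. The terms with $P_i^0=P_i^1$ for some $i$ contribute $O_j\big(\sum_{i\in I'}d_iq^{-d_i}\big)$.

In the other terms, let $\Sigma$ consist of the $2j$ primes $P_i^0,P_i^1$. Fix all primes except $P_R$, and condition as in Lemma \ref{cheb} with $d=d_R$. The factors $c_R$ become constant. By \eqref{frobbraid},
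\[
\beta(D_\epsilon)_I=k_\epsilon\,\mathrm{pr}_\epsilon(\tilde\beta),
\]
where $k_\epsilon\in\BB_I$ is constant and $\mathrm{pr}_\epsilon:\widetilde\BB\to\BB_I$ deletes the strands of the unused primes.

Let $\tilde b\in\widetilde\BB$ be the commutator $b$, formed with the strands of the $P_i^1$ and of $P_R$. Then $\mathrm{pr}_\epsilon(\tilde b)$ equals $b$ for $\epsilon=\one$, and is trivial for all other $\epsilon$. So the product of the factors $h$ in \eqref{box} equals $\Psi(\tilde\beta\tilde b)-\Psi(\tilde\beta)$, where
\[
\Psi(\tilde\beta)=g\big(k_\one\,\mathrm{pr}_\one(\tilde\beta)\big)\prod_{\epsilon\ne\one}h\big(k_\epsilon\,\mathrm{pr}_\epsilon(\tilde\beta)\big).
\]
This function is $O_j(1)$ and factors through $\widetilde\BB/\widetilde\NN\widetilde\BB^{(j+2)}$. Since $S$ is $j$-spaced, $m\le2j\,d_R^{1/(j+2)}$. By Lemma \ref{cheb}, the conditional mean of $\Psi(\tilde\beta\tilde b)-\Psi(\tilde\beta)$ is $O_j(q^{-d_R/3})$.

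All the degrees involved are at least $\ln^3n$. Therefore $|\mathcal T|^{2^j}\ll_j\exp(-\frac13\ln^3n)$. The number of terms \eqref{term} is $\exp(O_j(\ln^2n))$, and Theorem \ref{invariance} follows. \qed

\end{document}
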